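\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}\def\PP{{\mathbb P}}
\def\g{{\mathfrak g}}\def\n{{\mathfrak n}}\def\p{{\mathfrak p}}\def\fl{{\mathfrak l}}
\def\cB{{\mathcal B}}\def\cP{{\mathcal P}}
\def\tA{{\widetilde A}}\def\tB{{\widetilde{\mathcal B}}}\def\tM{{\widetilde M}}\def\tU{{\widetilde U}}
\def\bW{{\overline W}}
\DeclareMathOperator{\Kill}{Kill}\DeclareMathOperator{\Is}{Is}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On hyperbolic attractors preserving a rigid geometric structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

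\begin{abstract}
We study smooth diffeomorphisms preserving a rigid geometric structure in the sense of Gromov, for instance an affine connection. We show that they have no strange hyperbolic attractor: every mixing hyperbolic attractor is a smooth infranilmanifold, on which the dynamics is affine. We then prove that an Anosov diffeomorphism preserving such a structure is automatically transitive. It is therefore smoothly conjugate to an affine map of an infranilmanifold. This extends a theorem of Benoist and Labourie, who assumed both transitivity and the smoothness of the stable and unstable foliations.
\end{abstract}

\maketitle

\section{Introduction}

All known Anosov diffeomorphisms are topologically conjugate to affine maps of infranilmanifolds. Two questions have been open since Smale's survey \cite{Sm}: are there other examples, and is every Anosov diffeomorphism transitive? The answers are known in codimension one (Franks \cite{Fr}, Newhouse \cite{Ne}), on infranilmanifolds (Manning \cite{Ma}), and under pinching conditions (Brin--Manning \cite{BM}). Hyperbolic attractors are much more varied, as shown by solenoids and by the DA and Plykin attractors (see \cite{Wi}).

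Gromov \cite{Gr} and D'Ambra--Gromov \cite{DG} proposed that chaotic dynamics preserving a \textit{rigid geometric structure} should be classifiable (see also \cite{Fi}). Affine connections, pseudo-Riemannian metrics, projective structures, and conformal structures of any signature in dimension at least $3$ are such structures. For Anosov diffeomorphisms, this leads to the following problem.

\medskip
\noindent\textbf{Problem.} \textit{Is every Anosov diffeomorphism preserving a smooth rigid geometric structure transitive, and smoothly conjugate to an affine map of an infranilmanifold?}
\medskip

The main result in this direction is due to Benoist and Labourie \cite{BL}. They obtain the conjugacy for a \textit{transitive} Anosov diffeomorphism which preserves a smooth connection and whose stable and unstable foliations are \textit{of class $C^\infty$}. Feres \cite{Fe} treats invariant connections for volume preserving $\frac12$-pinched diffeomorphisms, and flat affine structures are the subject of \cite{Ts}. Invariant connections are also a central tool in the recent classification of Anosov actions of higher rank lattices \cite{LM}.

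In general one meets two difficulties. The foliations are only H\"older continuous, so they cannot be added to the geometric structure. Moreover, without transitivity there is no dense orbit to which Gromov's open-dense orbit theorem could be applied. We are thus led to study attractors first. Unless otherwise stated, manifolds, maps and geometric structures are $C^\infty$.

\begin{theorem}\label{thm:attr}
Let $A$ be a mixing hyperbolic attractor of a diffeomorphism $f$. Assume that $f$ preserves a rigid geometric structure on the basin of $A$. Then $A$ is a smooth submanifold, and $f|_A$ is smoothly conjugate to a hyperbolic affine map of an infranilmanifold (possibly a point).
\end{theorem}

In particular, no smooth model of a solenoid, of a DA attractor or of a Plykin attractor preserves a connection on its basin. Our second result solves the problem above.

\begin{theorem}\label{thm:anosov}
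Let $f$ be an Anosov diffeomorphism of a closed connected manifold, preserving a rigid geometric structure. Then $f$ is transitive. Consequently, it is smoothly conjugate to a hyperbolic affine map of an infranilmanifold.
\end{theorem}

Theorem~\ref{thm:anosov} is not a formal consequence of Theorem~\ref{thm:attr}. Indeed, the product of a hyperbolic toral automorphism and a hyperbolic homography of $\RR\PP^1$ is an Axiom~A diffeomorphism preserving a rigid structure, and it has a proper attractor.

In \S\ref{sec:kill} we show that local Killing fields form a flat bundle, and that a leaf is recognized by the Killing fields tangent to it. The leaf spaces thus map equivariantly to projective spaces. In \S\ref{sec:split} we deduce that the attractor is \textit{splitting}: on the covering, every stable leaf meets every unstable leaf. The main tool is an inequality (Proposition~\ref{pro:linked}) obtained by concatenating orbit segments of extremal growth. The same inequality shows in \S\ref{sec:nil} that the covering group is virtually nilpotent, which leads to Theorem~\ref{thm:attr}. In \S\ref{sec:trans} we extend the action of the resulting nilpotent Lie group to the basin, and we show that for an Anosov diffeomorphism the basin has no boundary. Some questions are collected in \S\ref{sec:concl}.

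Several ingredients come from earlier work. Hyperbolic elements in isotropy algebras, and the vanishing of the center of the Killing algebra, appear in \cite{BL}. The role of splitting goes back to \cite{Fr}. Lemma~\ref{le:connect} is in the spirit of \cite{AS}, and we use it as irreducibility is used for matrix products in \cite{Feng}. The estimates on singular directions are those of \cite{BPS}, and the passage to local fields is due to Tits \cite{Ti}.

\section{Preliminaries}

The letters $C,c,L>0$ and $\tau\in(0,1)$ denote constants which may change from line to line.

\subsection{Rigid geometric structures}\label{sub:rigid}
We refer to \cite{Gr,Be}. Let $\mathcal D^r$ be the real algebraic group of $r$-jets of diffeomorphisms of $(\RR^{\dim M},0)$. A \textit{geometric structure} of order $r$ on $M$ is a $\mathcal D^r$-equivariant map $\varphi$ from the bundle of $r$-frames to a smooth real algebraic variety with an algebraic action of $\mathcal D^r$. For $j\ge r$ it has a prolongation $\varphi^j$ of order $j$. The $j$-jets of diffeomorphisms fixing $x$ and preserving $\varphi^j$ at $x$ form a real algebraic group $\Is^j(x)$.

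The structure is \textit{rigid} if, for some $k\ge r$ and all $x$, the map $\Is^{k+1}(x)\to\Is^k(x)$ is injective. The same then holds for all $j\ge k$, and a local isometry with connected domain is determined by its $k$-jet at one point.

Killing fields are the solutions of a linear equation $\cP X=0$ of order $r$, which is preserved by isometries. Let $\Kill^j(x)$ be the space of $j$-jets at $x$ of vector fields $X$ such that the $(j-r)$-jet of $\cP X$ vanishes at $x$. Its elements vanishing at $x$ form the Lie algebra of $\Is^j(x)$. Hence $\Kill^{j+1}(x)\to\Kill^j(x)$ is injective for $j\ge k$.

We will use the Frobenius theorem in the following form. Assume that, on an open set, $\dim\Kill^j(x)$ depends neither on $x$ nor on $j\ge j_0$. Then $\Kill^{j_0}$ carries a flat connection, induced by the Spencer operator, whose parallel sections are the jets of local Killing fields.

\subsection{Hyperbolic attractors}
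A \textit{mixing hyperbolic attractor} is a compact hyperbolic set $A$, on which $f$ is topologically mixing, of the form $\bigcap_{n\ge0}f^n(\mathcal U)$ for an open set $\mathcal U$ with $f(\overline{\mathcal U})\subset\mathcal U$. The following facts are classical \cite{Bo,HPS}. The set $A$ contains its unstable leaves and has local product structure, and its periodic points are dense. The basin $\cB$ is open and connected, and it is the union of the stable leaves of $A$. Every unstable leaf is dense in $A$. Every stable leaf is dense in $\cB$ and meets $A$ in a dense subset.

We treat two situations together. In the first one, that of Theorem~\ref{thm:attr}, we put $U=\cB$. In the second one $f$ is an Anosov diffeomorphism of a closed connected manifold $M$, and we put $U=M$. In both cases $f$ preserves a rigid structure on $U$.

Let $\tU$ be the universal covering of $U$. Let $\tB\subset\tU$ be a component of the preimage of $\cB$, and let $\tA$ be the preimage of $A$ in $\tB$. We denote by $\Lambda$ the group of lifts of powers of $f$ which preserve $\tB$. A lift of $f^k$ has \textit{height} $k$. The subgroup $\Gamma$ of elements of height $0$ is the deck group of $\tB\to\cB$. We fix $F\in\Lambda$ of height $1$, and a point $o\in\tA$ fixed by some $P\in\Lambda$ of positive height.

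For $z\in\tA$, let $W^s(z)$, $W^u(z)$ be the lifted leaves. We call $S(z)=W^s(z)\cap\tA$ a \textit{slice}, and give it the topology of the leaf. We use an adapted metric. The symbols $D^u(z)\subset W^u(z)$ and $D^s(z)\subset S(z)$ denote closed balls of a fixed radius $\varepsilon$, which is very small compared with the size of product neighborhoods.

\begin{lemma}\label{le:const}
A map defined on $\tA$ which is constant on slices and on unstable leaves is constant.
\end{lemma}

\begin{proof}
Extend it to $\tB$ so that it is constant on stable leaves. The extension is locally constant near $\tA$ by the local product structure, hence everywhere by applying powers of $F$. Finally, $\tB$ is connected.
\end{proof}

\subsection{Segments and connecting elements}
A compact set $K\subset\tA$ is \textit{fundamental} if $\Gamma K=\tA$. A \textit{$K$-segment} is an element $\lambda\in\Lambda$ of nonnegative height such that $\lambda K\cap K\ne\emptyset$. There are finitely many $K$-segments of each height. Following an orbit, one writes any $K$-segment of height $k\ge1$ as a product of $k$ $K$-segments of height $1$.

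For $z,a\in\tA$, let $\Lambda(z,a)$ be the set of $s\in\Lambda$ such that $s(\operatorname{int}D^u(z))$ meets $\operatorname{int}D^s(a)$.

\begin{lemma}\label{le:connect}
The group $\Lambda$ is finitely generated. For every finite dimensional representation $R$ of $\Lambda$, over any field, $R(\Lambda(z,a))$ and $R(\Lambda)$ have the same linear span.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of $\sigma\in\Lambda$ such that $\sigma W^u(o)$ meets $W^s(o)$, and let $\Lambda'$ be the group it generates. Every small product neighborhood in $\tA$ is crossed by leaves $\lambda W^u(o)$ and by leaves $\lambda'W^s(o)$. Any two of them, one of each kind, intersect, so that $\lambda\Lambda'=\lambda'\Lambda'$. This defines a locally constant equivariant map $\tA\to\Lambda/\Lambda'$. It is constant on unstable leaves, and also on slices, since powers of $F$ bring two points of a slice close together. By Lemma~\ref{le:const} it is constant, hence $\Lambda'=\Lambda$.

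Let $K$ be fundamental and a neighborhood of $o$. For $\sigma\in\Sigma$ and large $i$, the element $P^i\sigma P^i$ is a $K$-segment, and so is $P$. Hence $\Lambda$ is finitely generated.

By the Cayley--Hamilton theorem, the identity lies in the span of $\{R(P)^i: i\ge i_0\}$, for every $i_0$. If $\sigma,\sigma'\in\Sigma$, the inclination lemma gives $\sigma'P^i\sigma\in\Sigma$ for large $i$. Therefore the span of $R(\Sigma)$ is a finite dimensional unital algebra. It contains the inverses of the elements of $R(\Sigma)$, so it is the span of $R(\Lambda)$.

By density of the leaves, there are $\gamma_1,\gamma_2\in\Gamma$ such that $\gamma_1(\operatorname{int}D^u(z))$ meets $W^s(o)$ and $\gamma_2W^u(o)$ meets $\operatorname{int}D^s(a)$. Let $\sigma\in\Sigma$. By the inclination lemma, $\gamma_2P^i\sigma P^j\gamma_1\in\Lambda(z,a)$ for all large $j$ and all $i\ge i_0(j)$. Hence the span of $R(\Lambda(z,a))$ contains $R(\gamma_2\sigma\gamma_1)$, and the lemma follows.
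\end{proof}

\section{Killing fields and leaves}\label{sec:kill}

\subsection{The Killing algebra}
Let $\g$ be the Lie algebra of Killing fields on $\tU$. The isometries of $\tU$ act on it by automorphisms.

\begin{proposition}\label{pro:flat}
There is $j_0$ such that, for all $j\ge j_0$ and $z\in\tU$, the map $\g\to\Kill^j(z)$ is an isomorphism.
\end{proposition}

\begin{proof}
The function $d(x)=\min_{j\ge k}\dim\Kill^j(x)$ is upper semi-continuous on $U$ and $f$-invariant. We claim that $d(x)=d(y)$ if the points $x_n=f^nx$ and $y_n=f^ny$, $n\ge0$, stay in a compact set and are at distance $O(\tau^n)$.

Fix $j\ge k$, and let $N>j$. In a chart taken from a finite atlas, represent the elements of $\Kill^N(x_n)$ by polynomial vector fields $X$ of degree at most $N$. They form a space of dimension at least $d(x)$. By rigidity and compactness, the norm $\|X\|$ of the coefficients is comparable to the norm of the $k$-jet of $X$ at $x_n$, uniformly in $n$. Hence, for large $n$, the $j$-jet of $X$ at $y_n$ has norm at least $c_N\|X\|$. By Taylor's formula, the $(j-r)$-jet of $\cP X$ at $y_n$ has norm at most $C_N\tau^{n(N-j)}\|X\|$.

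Pulling back by $f^n$ distorts the norms of these jets by at most $L_j^n$, where $L_j$ does not depend on $N$. Choose $N$ such that $L_j^2\tau^{N-j}<1$. We obtain a sequence of spaces of $j$-jets at $y$, of dimension $d(x)$, on which the norm of the linear map defining $\Kill^j(y)$ tends to $0$. Thus $\dim\Kill^j(y)\ge d(x)$. The claim follows by symmetry.

If $f$ is Anosov, $d$ is constant on stable leaves and, using $f^{-1}$, on unstable leaves. Hence it is constant on $M$. If $U=\cB$, the subset of $A$ where $d|_A$ is maximal is closed and contains the trace of a stable leaf. So $d$ is constant on $A$, and then on $\cB$.

The closed sets $\{\dim\Kill^j>d\}$ are $f$-invariant and decreasing, with empty intersection. One of them misses the compact set $M$ (respectively $A$), and is therefore empty. We conclude by the Frobenius theorem.
\end{proof}

The norm of the $j_0$-jet at $z$ defines Euclidean norms $|\cdot|_z$ on $\g$ and on its exterior powers. They are smooth in $z$, $\Gamma$-equivariant, and comparable to a fixed norm when $z$ stays in a compact set.

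Recall that an element of a real algebraic group has a Jordan decomposition in that group, whose hyperbolic part is the exponential of an element of the Lie algebra. Since $\Is^{j_0+1}(q)$ acts algebraically on $\Kill^{j_0}(q)\simeq\g$, we get:

\begin{lemma}\label{le:inner}
If an isometry of $\tU$ fixes a point, the hyperbolic part of its action on $\g$ is $\exp(\ad D)$ for some $D\in\g$.
\end{lemma}

\subsection{Killing fields tangent to the leaves}
For $z\in\tA$, let $\p^u(z)$ (respectively $\p^s(z)$) be the space of elements of $\g$ which are everywhere tangent to $W^u(z)$ (respectively $W^s(z)$). The elements of $\fl(z)=\p^s(z)\cap\p^u(z)$ vanish at $z$.

\begin{proposition}\label{pro:tangent}
\begin{enumerate}
\item The spaces $\p^u(z)$ and $\p^s(z)$ have constant dimensions and are H\"older continuous in $z$.
\item $\p^s(z)+\p^u(z)=\g$. In particular $\fl(z)$ is continuous.
\item For every $z\in\tA$, some $D\in\fl(z)$ has a nondegenerate zero at $z$.
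\end{enumerate}
\end{proposition}

\begin{proof}
(1) Assume that the normal component of $X\in\g$ along $W^u(z)$ vanishes to order $j$ at $z$, and let $y\in W^u(z)$. The field $F^{-n}_*X$ has norm $O(L^n)$ at $F^{-n}z$, where $L$ is independent of $j$. For Killing fields this norm controls the $C^{j+1}$ norm on a ball of fixed size. So the normal component at $F^{-n}y$ is $O(L^n\tau^{jn})$, and that of $X$ at $y$ is $O(L^{2n}\tau^{jn})$.

Hence there is $j_1$ such that tangency to order $j_1$ at $z$ implies $X\in\p^u(z)$. Thus $\p^u(z)$ is the kernel of a linear map which depends on a finite jet of $W^u(z)$. Such jets are H\"older continuous in $z$, by interpolation, since local leaves are H\"older in the $C^0$ norm and bounded in every $C^j$ norm. The dimension of $\p^u$ is upper semi-continuous on $A$ and constant on the unstable leaves, which are dense. So it is constant, and $\p^u$ is H\"older. The proof for $\p^s$ is the same.

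(2) The supremum on $D^u(z)$ of the normal component of $X$ is a seminorm with kernel $\p^u(z)$. By (1) and compactness, it is uniformly equivalent to the quotient norm of $\g/\p^u(z)$. Now $F$ contracts the normal bundle of unstable leaves, and $F(D^u(z))\supset D^u(Fz)$. Hence $F$ uniformly contracts the bundle $\g/\p^u$. Similarly, $F^{-1}$ uniformly contracts $\g/\p^s$. A linear form vanishing on $\p^s(z)+\p^u(z)$ is then both uniformly expanded and uniformly contracted along the orbit of $z$. So it is zero.

(3) By (2), the property is open, and it is invariant. It is therefore enough to prove it at a point $z$ of any minimal subset of $A$. Fix $j\ge j_0,j_1$. To a $j$-frame $b$ over $A$, associate the triple $\Psi(b)$ formed by $\varphi^j(b)$ and the $j$-jets of the two leaves, read in $b$. The map $\Psi$ is continuous, $f$-invariant and $\mathcal D^j$-equivariant, with values in a variety on which $\mathcal D^j$ acts algebraically. The orbits of this action are locally closed. Over a minimal set, each orbit met by $\Psi$ lies in the closure of any other, so there is only one.

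Let $b$ be a frame at $z$, and let $f^{n_i}z\to z$ with $n_i\to+\infty$. The orbit map is open onto the orbit. Hence there are frames $b_i\to b$ at $f^{n_i}z$ with $\Psi(b_i)=\Psi(b)$. Read in $b$ and $b_i$, the jet of $f^{n_i}$ is an element of the algebraic stabilizer $Q$ of $\Psi(b)$. For large $i$ its linear part contracts $E^s$ and expands $E^u$. The logarithm of its hyperbolic part is thus an element of the Lie algebra of $Q$ with invertible linear part. By Proposition~\ref{pro:flat} and the choice of $j_1$, it is the jet of an element of $\fl(z)$.
\end{proof}

Let $\xi(z)$ and $\eta(z)$ be the lines representing $\p^u(z)$ and $\p^s(z)$ in the appropriate exterior powers of $\g$. These maps are H\"older and $\Lambda$-equivariant. The map $\xi$ is constant on unstable leaves, and $\eta$ is constant on slices.

\begin{corollary}\label{cor:inj}
The map $\xi$ is injective on each slice, and $\eta$ is injective on each unstable leaf.
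\end{corollary}

\begin{proof}
By Proposition~\ref{pro:tangent} and compactness, there is $\delta>0$ such that every $\fl(z)$ contains a field whose only zero in the $\delta$-ball around $z$ is $z$. If $z'\in S(z)$ and $\xi(z')=\xi(z)$, then $\fl(F^nz')=\fl(F^nz)$ for all $n$. Taking $n$ large, we get $z'=z$. The proof for $\eta$ is the same.
\end{proof}

\section{The attractor is splitting}\label{sec:split}

This section is devoted to the following statement.

\begin{theorem}\label{thm:split}
For all $z,z'\in\tA$, the leaves $W^s(z)$ and $W^u(z')$ meet in exactly one point.
\end{theorem}

\subsection{Domination}
Let $W$ be the linear span of $\xi(\tA)$. It is a representation of $\Lambda$.

\begin{proposition}\label{pro:dom}
There is a continuous equivariant family of hyperplanes $H(z)\subset W$, constant on slices, such that $W=\xi(z)\oplus H(z)$ and
\[
|F^nw|_{F^nz}\le C\tau^n|F^nv|_{F^nz}\qquad(n\ge0)
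\]
for all $v\in\xi(z)$ and $w\in H(z)$ of norm one at $z$.
\end{proposition}

\begin{proof}
Let $W(z)$ be the span of $\xi(S(z))$. Its dimension is lower semi-continuous on $A$ and constant on slices, hence constant. By compactness, $W(z)$ is spanned by the image of a ball of $S(z)$ of uniform radius. Applying a power of $F$, we see that any ball around $z$ suffices. By local unstable holonomy, $W(z)$ is constant on unstable leaves. Lemma~\ref{le:const} gives $W(z)=W$.

Thus, for each $z$, there are unit vectors $v_i\in\xi(y_i)$, with $y_i\in D^s(z)$, which form a basis of $W$, uniformly in $z$. Since $\xi$ is H\"older, the usual bounded distortion argument shows that $|F^nv_i|_{F^nz}$ is comparable to $|F^nv|_{F^nz}$. Moreover the angle between $F^nv_i$ and $\xi(F^nz)$ is $O(\tau^n)$. Hence the map $W/\xi(z)\to W/\xi(F^nz)$ induced by $F^n$ has norm at most $C\tau^n|F^nv|_{F^nz}$.

An invariant subbundle which dominates the quotient has a continuous invariant complement $H$, satisfying the required inequality. The space $H(z)$ consists of the vectors $w$ with $|F^nw|_{F^nz}=o(|F^nv|_{F^nz})$. So it only depends on $S(z)$.
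\end{proof}

\begin{lemma}\label{le:proper}
For every $c>0$ there is $r\ge0$ with the following property. If $p\in S(z)$ and the angle between $\xi(p)$ and $H(z)$, measured at $z$, is at least $c$, then $F^rp\in D^s(F^rz)$. In particular, $\xi$ is a homeomorphism from $S(z)$ onto a closed subset of $\PP(W)\setminus\PP(H(z))$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:inj} and compactness, the angle between $\xi(p')$ and $\xi(z')$ is at least some $c_0>0$ whenever $p'\in F^{-1}D^s(Fz')\setminus D^s(z')$. By Proposition~\ref{pro:dom}, the angle between $\xi(F^np)$ and $\xi(F^nz)$ is at most $C(c)\tau^n$. This bounds the last $n\ge0$ such that $F^np\notin D^s(F^nz)$. For the second assertion, note that $\xi(p)\not\subset H(p)=H(z)$, and that $\xi|_{S(z)}$ is injective and proper.
\end{proof}

Put $W_0=\bigcap_zH(z)$ and $\bW=W/W_0$. We keep the notation $\xi$, $H$ for the images in $\bW$, where Proposition~\ref{pro:dom} still holds.

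\begin{lemma}\label{le:irr}
The representation $\bW$ is irreducible.
\end{lemma}

\begin{proof}
Let $V\subset W$ be an invariant subspace not contained in some $H(z)$. Iterating forward and passing to a limit, we find $z'$ with $\xi(z')\subset V$. The set of such points is closed, $\Gamma$-invariant and saturated by unstable leaves. So it is $\tA$, and $V=W$.
\end{proof}

Fix a Euclidean norm on $\bW$. Let $\sigma_1(\lambda)\ge\sigma_2(\lambda)$ be the two largest singular values of $\lambda$ on $\bW$, the second being defined if $\dim\bW\ge2$. Let $K$ be fundamental, let $\lambda$ have height $k\ge0$, and assume that $z,\lambda z\in K$. Proposition~\ref{pro:dom} gives, for a unit vector $v\in\xi(z)$,
\begin{equation}\label{eq:seg}
|\lambda v|\ge c\,\sigma_1(\lambda),\qquad \sigma_2(\lambda)\le C\tau^k\sigma_1(\lambda).
\end{equation}

\subsection{Linked elements}

\begin{definition}
An element $\lambda\in\Lambda$ is \textit{$K$-linked} if there are $y,z\in K$ such that $\lambda W^u(y')$ meets $W^s(z')$ for all $y'\in D^s(y)$ and $z'\in D^u(z)$.
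\end{definition}

No bound is required on the position of the intersection points. We will see that linked elements nevertheless obey the same estimates as segments.

Let $R$ be an irreducible representation of $\Lambda$ on a finite dimensional normed space over a local field. Let $w$ be one of the two functions $1$ and $\sigma_1^2$ on $\Lambda$, and put $\theta(\lambda)=\|R(\lambda)\|/w(\lambda)$. The function $w$ is submultiplicative. By \eqref{eq:seg}, it is multiplicative up to a bounded factor for consecutive $K$-segments of one orbit. Let $m_k$ be the maximum of $\theta$ on the $K$-segments of height $k$.

\begin{proposition}\label{pro:linked}
For every fundamental $K$ there is $C$ such that $\theta(\lambda)\le Cm_k$ for all $K$-linked elements $\lambda$ of height $k\ge0$.
\end{proposition}

\begin{proof}
Let $z,a\in K$, let $v$ be a nonzero vector and $\phi$ a nonzero linear form. By irreducibility and Lemma~\ref{le:connect}, there is $s\in\Lambda(z,a)$ with $\phi(R(s)v)\ne0$. These conditions are open. By compactness, we can take $s$ in a fixed finite set $\mathcal E$, and require $|\phi(R(s)v)|\ge c|\phi||v|$.

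Let $\lambda$ be $K$-linked, with associated points $y,z$. By transversality and compactness there is an integer $r$, depending on $\lambda$, such that
\begin{equation}\label{eq:r}
F^{-r}D^s(F^rz')\cap\lambda F^rD^u(F^{-r}y')\ne\emptyset
\end{equation}
for all $y'\in D^s(y)$ and $z'\in D^u(z)$.

Let $N$ be large. Let $\beta$ be a $K$-segment of height $N$ with $\theta(\beta)=m_N$, and let $a\in K$ be such that $\beta a\in K$. Applying the first paragraph twice, we find $s'\in\mathcal E\cap\Lambda(\beta a,y)$ and then $s\in\mathcal E\cap\Lambda(z,a)$ such that the element $\Theta=\beta s\lambda s'\beta$ satisfies
\[
\|R(\Theta)\|\ge c^2\|R(\beta)\|^2\|R(\lambda)\|.
\]
Since $w$ is submultiplicative and $\mathcal E$ is finite,
\begin{equation}\label{eq:low}
\theta(\Theta)\ge c\,m_N^2\,\theta(\lambda).
\end{equation}

Choose $y'\in D^s(y)\cap s'D^u(\beta a)$ and $z'\in D^u(z)\cap s^{-1}D^s(a)$. Let $p$ be a point of the set \eqref{eq:r}. Then $(\lambda s')^{-1}p$ lies on $W^u(\beta a)$ and $sp$ lies on $W^s(a)$, at leafwise distances from $\beta a$ and $a$ which are bounded independently of $N$. Hence, if $N$ is large enough, the point $q=(\lambda s'\beta)^{-1}p$ satisfies
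\[
q\in D^u(a),\qquad\Theta q=\beta sp\in D^s(\beta a).
\]
So $\Theta$ comes from an actual orbit, which starts and ends near $K$. Its height is $2N+k+O(1)$. Cut this orbit into three consecutive $K$-segments of heights $N$, $k$, $N$. Then $\Theta$ is their product, multiplied on both sides by elements of a finite set which depends only on $K$ and $\mathcal E$. Therefore $\theta(\Theta)\le Cm_N^2m_k$. The constants here and in \eqref{eq:low} depend neither on $\lambda$ nor on $N$, and the proposition follows.
\end{proof}

\begin{corollary}\label{cor:gap}
Assume $\dim\bW\ge2$. Every $K$-linked element $\lambda$ of height $k\ge0$ satisfies $\sigma_2(\lambda)\le C\tau^k\sigma_1(\lambda)$.
\end{corollary}

\begin{proof}
In characteristic zero, tensor products of semisimple representations are semisimple (Chevalley). By Lemma~\ref{le:irr}, $\bigwedge^2\bW$ is thus a sum of irreducible representations. The norm of $\lambda$ on $\bigwedge^2\bW$ is $\sigma_1(\lambda)\sigma_2(\lambda)$. Apply Proposition~\ref{pro:linked} to each summand with $w=\sigma_1^2$, and note that $m_k\le C\tau^k$ by \eqref{eq:seg}.
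\end{proof}

\subsection{Proof of Theorem \ref{thm:split}}
Uniqueness follows from Corollary~\ref{cor:inj}. For existence, fix $z_0\in\tA$. Consider the sequences $(y_m)_{m\ge0}$ such that
\[
y_0=z_0,\qquad y_{m+1}\in F^mD^s(F^{-m}y_m).
\]
They converge, and their limits form a compact set $Y\subset S(z_0)$. For each such sequence, with limit $y$, the set $Y$ contains all the sets $F^mD^s(F^{-m}y_m)$. Moreover the distance from $F^{-m}y_m$ to $F^{-m}y$ is at most $\varepsilon/(1-\tau)$. Let
\[
\Omega=\{x\in W^u(z_0):\ W^s(x)\text{ meets }W^u(y)\text{ for all }y\in Y\}.
\]
This set is open in $W^u(z_0)$ and contains $z_0$. We will show that $\Omega=W^u(z_0)$.

Assume that $\Omega$ has a boundary point $\bar x$. Let $K$ be a fundamental set containing $Y$ and a neighborhood of $\bar x$ in its unstable leaf. Take $x\in\Omega$ close to $\bar x$, and let $n\ge0$ be minimal such that $F^{-n}D^u(F^nx)\subset\Omega$. Then $n\to\infty$ as $x\to\bar x$. The constants $C$ below do not depend on $x$.

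Choose $\lambda$ of height $n$ with $\lambda x\in K$. By minimality, the connected set $F^{1-n}D^u(F^{n-1}x)$ contains a point $x^*\in\partial\Omega$. The point $\lambda x^*$ lies in a compact set independent of $x$. As $x^*\notin\Omega$, there is $y^*\in Y$ such that $W^s(x^*)\cap W^u(y^*)=\emptyset$.

\medskip
\textit{Claim 1: $\xi(y^*)\subset H(x^*)$.}
Suppose not. For $x'\in\Omega$ near $x^*$, let $p\in W^s(x')\cap W^u(y^*)$. Since $\xi(p)=\xi(y^*)$, Lemma~\ref{le:proper} gives $F^rp\in D^s(F^rx')$, with $r$ independent of $x'$. If $x'$ is close enough to $x^*$, then $F^rx^*\in D^u(F^rx')$. By the local product structure, $W^s(x^*)$ meets $W^u(p)=W^u(y^*)$. This is a contradiction.

\medskip
Claim 1 forces $\dim\bW\ge2$, since otherwise $H\equiv W_0$ contains no line $\xi(y)$. From now on we work in $\PP(\bW)$, where the distance is the sine of the angle.

\medskip
\textit{Claim 2: $\dist(\lambda\xi(y^*),\xi(\lambda x))\le C\tau^n$.}
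Let $(y_m)$ be a sequence as above with limit $y^*$. Choose $\mu_m\in\Lambda$ of height $-m$ with $\mu_my^*\in K$ and $\mu_0=1$, and put $h_m=\lambda\mu_m^{-1}$. The points $\mu_my_m$ lie in a fixed fundamental set $K'\supset K$. We have
\[
\lambda^{-1}D^u(\lambda x)\subset\Omega,\qquad\mu_m^{-1}D^s(\mu_my_m)\subset Y.
\]
Hence $h_m$ is $K'$-linked, and Corollary~\ref{cor:gap} gives
\begin{equation}\label{eq:hm}
\sigma_2(h_m)\le C\tau^{n+m}\sigma_1(h_m).
\end{equation}

When $\sigma_2(g)<\sigma_1(g)$, let $E(g)$ be the major axis of the image of the unit ball under $g$. For every unit vector $v$,
\begin{equation}\label{eq:axis}
\dist(\RR gv,E(g))\le\sigma_2(g)/|gv|.
\end{equation}
It follows that $\dist(E(gb),E(g))\le\|b\|\,\|b^{-1}\|\,\sigma_2(g)/\sigma_1(g)$. Now $h_m^{-1}h_{m+1}=\mu_m\mu_{m+1}^{-1}$ is a $K$-segment of height $1$, so it belongs to a finite set. By \eqref{eq:hm}, the sequence $E(h_m)$ converges, and its limit is within $C\tau^n$ of $E(h_0)=E(\lambda)$.

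By \eqref{eq:seg} and \eqref{eq:axis}, $E(\lambda)$ is within $C\tau^n$ of $\xi(\lambda x)$. It remains to identify the limit. Let $v_m\in\xi(\mu_my^*)$ be a unit vector. Applying \eqref{eq:seg} to the segment $\mu_m^{-1}$, we get $|h_mv_m|\ge c(\lambda)\sigma_1(h_m)$. Since $h_mv_m\in\lambda\xi(y^*)$, the limit is $\lambda\xi(y^*)$, by \eqref{eq:hm} and \eqref{eq:axis}. The claim is proved.

\medskip
We have $\xi(\lambda x)=\xi(\lambda x^*)$ and $\lambda\xi(y^*)\subset H(\lambda x^*)$. But $\xi$ and $H$ are uniformly transverse on compact sets. For large $n$ this contradicts Claim 2. Hence $\Omega=W^u(z_0)$.

Let $\mathcal S(z)$ be the set of stable leaves meeting $W^u(z)$. Since $D^s(z_0)\subset Y$, we have proved that $\mathcal S(z_0)\subset\mathcal S(y)$ for all $y\in D^s(z_0)$. By symmetry, and applying powers of $F$, the map $\mathcal S$ is constant on slices. By Lemma~\ref{le:const} it is constant, and this proves the theorem. \qed

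\section{Attractors are infranilmanifolds}\label{sec:nil}

\subsection{The covering group is virtually nilpotent}
By Theorem~\ref{thm:split} and Corollary~\ref{cor:inj}, the equivariant map $\Phi=(\eta,\xi)$ is injective on $\tA$, and its image is $\eta(\tA)\times\xi(\tA)$. In particular, $\Gamma$ acts faithfully on $\g$.

\begin{proposition}\label{pro:unip}
Some finite index subgroup $\Gamma_0\subset\Gamma$, normal in $\Lambda$, acts on $\g$ by unipotent automorphisms.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:split}, every element of $\Gamma$ is $K$-linked. By Proposition~\ref{pro:linked} with $w=1$ and $k=0$, the group $\Gamma$ is bounded in every irreducible representation of $\Lambda$ over a local field.

Since $\Lambda$ is finitely generated, its action on $\g$ is defined over a finitely generated field. Let $t$ be an eigenvalue of some $\gamma\in\Gamma$. If $t$ is not a root of unity, the field obtained by adjoining $t$ embeds in a local field in which $|t|\ne1$ \cite[Lemma 4.1]{Ti}. The powers of $\gamma$ are then unbounded in an irreducible subquotient, which is impossible.

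Finally, a finitely generated subgroup of $\mathrm{GL}_d(\mathbb C)$ has a normal subgroup of finite index whose elements have no root of unity other than $1$ as an eigenvalue \cite[Theorem 6.11]{Ra}. We apply this to the image of $\Lambda$, and intersect with $\Gamma$.
\end{proof}

The quotient $\Gamma_0\backslash\tA$ is a finite covering of $A$, hence a finite union of mixing attractors for a power of $F$. Their basins are open and disjoint, and they cover the connected set $\Gamma_0\backslash\tB$. So there is only one. Consequently $\Gamma_0W^u(o)$ and $\Gamma_0S(o)$ are dense in $\tA$.

Being unipotent and normal, $\Gamma_0$ acts trivially on the irreducible space $\bW$. By density, $\xi$ is constant in $\PP(\bW)$. Hence $\dim\bW=1$, that is, $H(z)=W_0$ for all $z$. By Lemma~\ref{le:proper}, $\xi(\tA)=\xi(S(o))$ is closed in the affine space $\PP(W)\setminus\PP(W_0)$.

Proposition~\ref{pro:dom} and Lemmas~\ref{le:proper} and \ref{le:irr} apply verbatim to $\eta$, after replacing $F$ by $F^{-1}$ and exchanging slices with unstable leaves. So $\eta(\tA)$ is also closed in a $\Lambda$-invariant affine chart. These lemmas and the local product structure also show that $\Phi$ is a homeomorphism onto its image.

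\subsection{The nilpotent model}
Let $N\subset\operatorname{Aut}(\g)$ be the Zariski closure of $\Gamma_0$, and let $\n$ be its Lie algebra. The group $N$ is unipotent, hence connected and simply connected, and it is normalized by $\Lambda$. It acts on both affine charts by unipotent affine maps. Its orbits there are closed, by the Kostant--Rosenlicht theorem \cite{Ro}.

If $\gamma_i\in\Gamma_0$ tends to $1$ in $N$, then $\Phi(\gamma_io)\to\Phi(o)$. So $\gamma_io\to o$, and $\gamma_i=1$ for large $i$. Thus $\Gamma_0$ is discrete and Zariski dense in $N$. It is therefore a cocompact lattice \cite[Chapter II]{Ra}.

Flows by translations on compact nilmanifolds are distal, so all their points are recurrent \cite{AGH}. We will use this fact twice, in the following form.

\begin{lemma}\label{le:rec}
Let $\Gamma'$ be a lattice in $N$, and let $v\in\n$ be nonzero. There are $t_i\to\infty$, $\gamma_i\in\Gamma'\setminus\{1\}$ and $n_i\to1$ such that $\exp(t_iv)=\gamma_in_i$.
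\end{lemma}

\begin{proposition}\label{pro:psi}
Conjugation by $P$ is a hyperbolic automorphism of $N$. The formula $\Phi(\psi(n))=n\Phi(o)$ defines a homeomorphism $\psi:N\to\tA$, which conjugates $\Lambda$ to a group of affine maps.
\end{proposition}

\begin{proof}
The stabilizer of $\Phi(o)$ in $N$ is algebraic, hence connected. If it contained a nontrivial one-parameter subgroup, Lemma~\ref{le:rec} would give $\gamma_i\ne1$ with $\gamma_i^{-1}\Phi(o)=n_i\Phi(o)\to\Phi(o)$. This is impossible, so the stabilizer is trivial.

Write $\n=\n^-\oplus\n^0\oplus\n^+$, according as the eigenvalues of $P$ have modulus smaller than, equal to or larger than $1$. By Proposition~\ref{pro:dom}, $\xi(o)$ is the eigenline of a simple eigenvalue of $P$ on $W$, of strictly maximal modulus. Hence $\n^0\oplus\n^+$ preserves this line and, acting nilpotently, annihilates it. Similarly $\n^-\oplus\n^0$ annihilates $\eta(o)$. It follows that $\n^0=0$.

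Put $N^\pm=\exp\n^\pm$. As for every hyperbolic automorphism of a nilmanifold, $N=N^-N^+$ and the sets $\Gamma_0N^\pm$ are dense in $N$ \cite{Sm}. So $\Gamma_0\xi(o)$ is dense in $N\xi(o)$, and it is also dense in $\xi(\tA)$. Both sets are closed in the affine chart, hence they are equal. Likewise $N\eta(o)=\eta(\tA)$. Since $N=N^-N^+$, we get
\[
N\Phi(o)=N\eta(o)\times N\xi(o)=\Phi(\tA).
\]
Thus $\psi$ is a continuous $\Gamma_0$-equivariant bijection. It is a homeomorphism because both quotients are compact. Finally, if $\lambda o=\psi(n_\lambda)$, then $\lambda\psi(n)=\psi(\lambda n\lambda^{-1}\cdot n_\lambda)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:attr}}\label{sub:smooth}
The group $\Gamma$ acts freely on $N$ by affine maps, and its finite index subgroup $\Gamma_0$ acts by left translations. So $\Gamma\backslash N$ is an infranilmanifold, and $\psi$ conjugates $f|_A$ to a hyperbolic affine map. We have to show that $\psi$ is a smooth immersion.

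By Lemma~\ref{le:inner}, the hyperbolic part of $P$ on $\g$ is $\exp(\ad D)$. The elements of $\n$ are derivations of $\g$. As $\n^0=0$, the map $v\mapsto[\ad D,v]=-\ad(vD)$ is a bijection of $\n$. Hence $\n\subset\ad\g$. Choose a linear map $v\mapsto\hat v$ from $\n$ to $\g$ such that $v=-\ad\hat v$. The local flow $\phi^t_v$ of $\hat v$ then acts on $\g$ by $\exp(tv)$.

Let $z=\psi(n)$, and let $D_z\in\fl(z)$ have a nondegenerate zero at $z$. The field $\exp(tv)D_z$ vanishes at $\phi^t_v(z)$. It belongs to $\fl(\psi(\exp(tv)n))$, so it also vanishes at $\psi(\exp(tv)n)$. For small $t$ it has only one zero near $z$. Therefore
\begin{equation}\label{eq:flow}
\psi(\exp(tv)n)=\phi^t_v(\psi(n)),
\end{equation}
first for small $t$, and then for all $t$. This shows that $\psi$ is smooth. If $\hat v$ vanishes at $\psi(n)$, then $v=0$ by \eqref{eq:flow} and the injectivity of $\psi$. So $\psi$ is an immersion. \qed

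\section{Anosov diffeomorphisms are transitive}\label{sec:trans}

We now assume that $f$ is Anosov and that $U=M$. By the spectral decomposition, a power of $f$ has a mixing attractor $A$. We replace $f$ by this power, and keep all the previous notation. Our goal is to show that $\tB$ has empty boundary in $\tM$.

\subsection{The action of $N$ on the basin}

\begin{lemma}\label{le:center}
The center of $\g$ is trivial.
\end{lemma}

\begin{proof}
Let $X$ be central. Let $Q$ be a lift of a positive power of $f$, fixing a point $q\in\tM$. By Lemma~\ref{le:inner}, the eigenvalues of $Q$ on the center have modulus $1$. So $Q^k_*X$ grows subexponentially. If $X$ were not tangent to $W^s(q)$ at some point $y$, the value of $Q^k_*X$ at $Q^ky$ would grow exponentially, while $Q^ky\to q$. Hence $X$ is tangent to $W^s(q)$.

Stable leaves of periodic points form a dense set, since the basins of the attractors do. Thus $X$ is everywhere tangent to $E^s$. It is tangent to $E^u$ for the same reason, so $X=0$.
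\end{proof}

The map $v\mapsto\hat v$ is therefore uniquely defined and $\Lambda$-equivariant, and it is an infinitesimal action of $N$ on $\tM$.

\begin{proposition}\label{pro:action}
The fields $\hat v$ are complete on $\tB$. They define an action of $N$ on $\tB$, for which a finite index subgroup $\Gamma_1\subset\Gamma_0$ acts by the corresponding deck transformations.
\end{proposition}

\begin{proof}
By \eqref{eq:flow}, the fields $\hat v$ are complete on $\tA$. Since $N$ is simply connected, each $n\in N$ defines a germ $\check n$ of isometry along $\tA$, and $n\mapsto\check n$ is a morphism.

For $\gamma\in\Gamma_0$, the germ $\zeta(\gamma)=\check\gamma^{-1}\circ\gamma$ fixes $\tA$ pointwise and acts trivially on $\g$. So it commutes with every $\check n$, and $\zeta$ is a morphism. By rigidity, $\zeta(\gamma)$ is determined by its jet at $o$. This jet lies in the kernel of the action of $\Is^{j_0+1}(o)$ on $\g$. This kernel is an algebraic group, and its Lie algebra is trivial by Lemma~\ref{le:center}. Hence it is finite. We put $\Gamma_1=\ker\zeta$.

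Let $\Delta$ be a small disc through $o$, transverse to $\tA$ and of complementary dimension. The map $(n,x)\mapsto\check n(x)$ is a germ along $N\times\{o\}$ of local diffeomorphism from $N\times\Delta$ to $\tB$. It is $\Gamma_1$-equivariant, and it sends the right invariant fields of $N$ to the fields $\hat v$. Since $\Gamma_1$ is cocompact, it is defined on all of $N\times\Delta$ after shrinking $\Delta$.

Its image is a $\Gamma_1$-invariant neighborhood of $\tA$ on which the fields $\hat v$ are complete. Every point of $\tB$ is sent into this neighborhood by a power of $P$, and $P$ permutes the fields $\hat v$. So they are complete on $\tB$, and $N$ acts on $\tB$. The two actions of $\Gamma_1$ agree near $\tA$, hence on $\tB$ by rigidity.
\end{proof}

\begin{lemma}\label{le:free}
If $v\ne0$, the field $\hat v$ does not vanish on the closure of $\tB$.
\end{lemma}

\begin{proof}
Assume that $\hat v(p)=0$, with $p$ in the closure of $\tB$. By Lemma~\ref{le:rec}, write $\exp(t_iv)=\gamma_i\exp(v_i)$, with $\gamma_i\in\Gamma_1\setminus\{1\}$ and $v_i\to0$. For large $i$, the maps $\phi_v^{t_i}$ and $\gamma_i\circ\phi^1_{v_i}$ are defined near $p$. They agree on $\tB$, hence at $p$. So $\gamma_i$ sends $\phi^1_{v_i}(p)$ to $p$. Since $\phi^1_{v_i}(p)\to p$, this is impossible for nontrivial deck transformations.
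\end{proof}

\subsection{The boundary of the basin}
The set $\tB$ is saturated by stable leaves and, by Proposition~\ref{pro:action}, invariant under the local flows $\phi^t_v$. The same holds for $\partial\tB$. We now use the notation $D^u(x)$ for all $x\in\tM$.

\begin{lemma}\label{le:return}
If $\partial\tB\ne\emptyset$, there are $p\in\partial\tB$ and $\lambda_j\in\Lambda$, with heights tending to $+\infty$, such that the points $\lambda_jp$ stay in a compact set.
\end{lemma}

\begin{proof}
Since $\tB$ is saturated by stable leaves, the unstable leaf $\mathcal L$ of a point of $\partial\tB$ meets $\tB$. Let $Z\ne\emptyset$ be the boundary of $\mathcal L\cap\tB$ in $\mathcal L$.

For $x\in\mathcal L\cap\tB$, let $n(x)\ge0$ be minimal such that $D^u(F^{n(x)}x)\subset\tB$. It tends to infinity as $x$ approaches a point of $Z$. If $n(x)\ge1$, minimality gives $p\in Z$ such that
\begin{equation}\label{eq:whit}
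\dist_u(F^{n(x)}x,F^{n(x)}p)<C_0,
\end{equation}
where $C_0$ depends only on $f$ and $\varepsilon$. Hence, for every $m$, the points $p\in Z$ satisfying \eqref{eq:whit} for some $x$ with $n(x)\ge m$ form an open dense subset of $Z$. By Baire's theorem, some $p\in Z$ satisfies \eqref{eq:whit} for a sequence $x_j$ with $n(x_j)\to\infty$.

The complement of $\cB$ in $M$ is closed and saturated by stable leaves. So the points of $M$ whose unstable $\varepsilon$-ball lies in $\cB$ are at a definite distance from this complement. Consequently there are $\gamma_j\in\Gamma$ such that the points $\gamma_jF^{n(x_j)}x_j$ stay in a compact subset of $\tB$. We take $\lambda_j=\gamma_jF^{n(x_j)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:anosov}}
Assume that $\partial\tB\ne\emptyset$. Let $p$ and $\lambda_j$ be given by Lemma~\ref{le:return}, and put
\[
V=\{v\in\n:\ \hat v(p)\in E^s(p)\}.
\]
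If $v\in V$, the value of the field $(\lambda_j)_*\hat v$ at $\lambda_jp$ tends to $0$. The points $\lambda_jp$ lie in a compact subset of the closure of $\tB$. By Lemma~\ref{le:free}, it follows that $\lambda_j\cdot v\to0$ in $\n$.

Let $(\n_i)$ be the lower central series of $\n$. The group $\Gamma_0$ acts trivially on $\n_i/\n_{i+1}$, and $P$ generates a finite index subgroup of $\Lambda/\Gamma_0$. Thus $\lambda_j$ acts on $\n_i/\n_{i+1}$ as $g_jP^{k_j}$, where $g_j$ lies in a finite set and $k_j\to+\infty$. Hence the image of $V\cap\n_i$ in $\n_i/\n_{i+1}$ is contained in the contracting subspace of $P$. Summing over $i$, we obtain $\dim V\le\dim\n^-$.

On the other hand, $\psi$ identifies $\n$ with $T_o\tA$, equivariantly with respect to $P$, and $T_o\tA$ contains $E^u(o)$. So $\dim\n^+=\dim E^u$. The map $v\mapsto\hat v(p)$ from $\n$ to $T_p\tM/E^s(p)$ has kernel $V$, and is therefore onto.

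It follows that the images of the local stable leaf of $p$ under the local flows $\phi^t_v$ fill a neighborhood of $p$. They are all contained in $\partial\tB$. This is absurd, since the boundary of an open set has empty interior.

Hence $\tB=\tM$. The basin of $A$ is the compact manifold $M$, so $A=M$, and our initial diffeomorphism is mixing. Theorem~\ref{thm:attr}, applied to it with $A=M$, gives the conjugacy. \qed

\section{Conclusion}\label{sec:concl}

For a mixing hyperbolic attractor preserving a rigid geometric structure, we have successively obtained linear models for the leaf spaces, the splitting property, and a nilpotent group acting transitively on the covering. In the Anosov case, this group then forces the attractor to be the whole manifold. We end with three questions that our arguments do not settle.

\subsection{What happens for flows?}
Theorem~\ref{thm:split} fails for flows, as geodesic flows of hyperbolic manifolds show. In Proposition~\ref{pro:linked}, the length of the concatenated orbit is given by the height morphism. For a flow without cross-section, it depends on the position of the intersection point. It would be interesting to classify the Anosov flows preserving a rigid structure, with no assumption on their splitting.

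\subsection{Is finite differentiability enough?}
The proof of Proposition~\ref{pro:flat} uses jets whose order depends on the contraction and expansion rates. We do not know whether Theorem~\ref{thm:anosov} holds for all invariant connections of class $C^2$. Compare with \cite{Fe}.

\subsection{Which basic sets can occur?}
The connectedness of unstable leaves is essential in \S\ref{sec:split}. We have therefore said nothing about basic sets of saddle type, whose stable and unstable slices may both be disconnected.

\end{document}
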